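\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title{\Large Hartshorne's conjecture for quadratic local complete intersections and linear bounds in higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

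\begin{abstract}
Let $X\subseteq\PP^{n+c}$ be an $n$-dimensional local complete intersection over an algebraically closed field of any characteristic. We prove that $X$ is a complete intersection if either $(i)$ $X$ lies on $c$ hypersurfaces which define it near one smooth point and whose degrees add up to less than $n$, or $(ii)$ $X$, reduced or not, is cut out by forms of degree $d$ and $n\geq\frac{5}{2}cd$. In particular, Hartshorne's conjecture holds in every characteristic for varieties cut out by quadrics, even when smoothness is weakened to the local complete intersection property.
\end{abstract}

\section{\normalsize Introduction}

The ground field $\Bbbk$ is algebraically closed, of arbitrary characteristic, and a variety is an integral scheme. Let $X\subseteq\PP^{N}$ be a closed subscheme of pure dimension $n$ and codimension $c=N-n$, with ideal sheaf $\cI_X$ and saturated homogeneous ideal $I_X$. We call $X$ a \textit{local complete intersection} (lci for short) if $\cI_X$ is locally generated by $c$ elements, and a \textit{complete intersection} if $I_X$ is generated by $c$ forms. We say that $X$ is \textit{defined in degree $d$} if $\cI_X(d)$ is globally generated, and that $X$ is \textit{quadratic} if it is defined in degree $2$.

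Hartshorne conjectured in \cite{Har74}, over any algebraically closed field, that a smooth variety with $n>2c$ is a complete intersection. This is open even for $c=2$. For smooth complex varieties, Ionescu and Russo proved the quadratic case in \cite{IR13}. Bertram, Ein and Lazarsfeld showed in \cite[Cor. 3]{BEL91} that a smooth complex variety defined in degree $d$ is a complete intersection when $N\geq 2cd$. Landsberg treated in \cite{Lan96} singular complex quadratic varieties with $n\geq 3c+\dim(\text{Sing}(X))-1$. All these results use characteristic zero. The characteristic-free criteria of Faltings \cite{Fal81} and Huneke \cite{Hun85} allow lci singularities, but their bounds depend on the number of equations or on the analytic spread. The theorems of Erman, Sam and Snowden \cite{ESS21} and of Fedorov \cite{Fed26} also hold in every characteristic. They require $X$ to be smooth up to a codimension which is large compared with $\deg(X)$, and the degree of a quadratic variety can be as large as $2^{c}$. For lci schemes there is moreover the Babylonian tower theorem \cite{Fle85, Coa12}, which concerns subschemes extending to arbitrarily large projective spaces.

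Our first theorem involves only $c$ equations and their behaviour at a single point.

\begin{thm} \label{thm: smooth point}
Let $X\subseteq\PP^{n+c}$ be an lci subscheme of dimension $n$. Assume that forms $f_1,\ldots,f_c\in I_X$ of degrees $d_1,\ldots,d_c$ generate $\cI_X$ at some smooth point of $X$. If $n>d_1+\cdots+d_c$, then $X$ is a complete intersection.
\end{thm}

\begin{cor} \label{cor: quadratic}
In every characteristic, a reduced quadratic lci subscheme with $n>2c$ is a complete intersection.
\end{cor}

Thus the quadratic case of Hartshorne's conjecture holds over all the fields for which it was posed. Neither inequality can be relaxed to allow equality, as the Grassmannian $\mathbb{G}(1,4)\subseteq\PP^{9}$ and the spinor variety $S^{10}\subseteq\PP^{15}$ show.

As in \cite{Bar75, BEL91, IR13}, we study the scheme $L$ of lines in $X$ through a point $x$. In our setting $L$ may be nonreduced and of excess dimension, and Kodaira vanishing is not available. The proof has two steps. We first show that one modification of the normal bundle at $x$ makes it trivial on all lines of $L$ simultaneously. We then use this modification to construct a complex on the blow-up of $\PP^{N}$ at $x$. Its restrictions to the exceptional divisor and to a hyperplane turn out to be isomorphic, and this determines the Betti numbers of $I_X$.

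For schemes which need not have a smooth point, we still get a bound which is linear in $c$ and in $d$.

\begin{thm} \label{thm: general}
Let $X\subseteq\PP^{n+c}$ be an lci subscheme of dimension $n$ defined in degree $d$. If $n\geq\frac{5}{2}cd$, then $X$ is a complete intersection.
\end{thm}

Here the normal bundle is not known in advance to be positive on lines. We compensate for this with an estimate of its Chern roots.

Section \ref{section: preliminaries} contains the facts on Chern classes that we need. Section \ref{section: lines} describes the lines through a point and the normal bundle along them. Both theorems are proved in Section \ref{section: main}, together with a bound on the codimension of the non-lci locus of a variety. These proofs use Proposition \ref{prop: criterion}, the second of the two steps above, which is established in Section \ref{section: criterion}.

\section{\normalsize Preliminaries} \label{section: preliminaries}

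We write $V(g_1,\ldots,g_m)$ for a zero scheme, and $\PP(W)$ for the space of lines in a vector space $W$. We will use the classical fact that a subscheme of $\PP^{m}$ defined by fewer than $m$ forms is nonempty and connected (see \cite{FL81}).

\subsection{\normalsize Numerical classes} \label{subsection: numerical}

Let $Y\subseteq\PP^{m}$ be a closed subscheme and $h=c_1(\OO_Y(1))$. By a \textit{class of degree $i$} on $Y$ we mean a homogeneous polynomial $\gamma$ of degree $i$, with rational coefficients, in Chern classes of vector bundles on $Y$. We call $\gamma$ \textit{numerical}, and write $\gamma\equiv\lambda h^{i}$, if there is $\lambda\in\QQ$ such that
$$\deg(\gamma\cap[Z])=\lambda\deg(Z)$$
for all subvarieties $Z\subseteq Y$ of dimension $i$. Products of numerical classes are numerical, and so are their restrictions to closed subschemes. In particular, the classes $c_1,\ldots,c_i$ of a vector bundle are numerical if and only if its classes $\ch_1,\ldots,\ch_i$ are. By the projection formula, $\gamma$ may be replaced by $\lambda h^{i}$ in any intersection number computed on a scheme proper over $Y$.

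The next lemma is a form of the self-intersection formula which allows $Y$ to have excess dimension.

\begin{lem} \label{lem: top Chern class}
Let $\cJ$ be the ideal sheaf of $Y\subseteq\PP^{m}$. If $E$ is a vector bundle of rank $b$ on $Y$ admitting a surjection $E^{\vee}\rightarrow\cJ/\cJ^{2}$, then $c_b(E)$ is numerical.
\end{lem}

\begin{proof}
The surjection embeds the normal cone $C=C_Y\PP^{m}$ into $E$. Consider the composition
$$A_b(\PP^{m})\rightarrow A_b(C)\rightarrow A_b(E)\cong A_0(Y),$$
where the first map is the specialization $[Z]\mapsto[C_{Z\cap Y}Z]$ of \cite[Prop. 5.2]{Ful98}. If $Z\subseteq Y$, then $C_{Z\cap Y}Z$ is the zero section over $Z$, so $[Z]$ is sent to $c_b(E)\cap[Z]$ by \cite[Example 3.3.2]{Ful98}. As $A_b(\PP^{m})\cong\mathbb{Z}$ by the degree, the lemma follows.
\end{proof}

\subsection{\normalsize Barth's theorem}

We need Barth's theorem \cite{Bar70} for lci schemes in arbitrary characteristic. Results of this kind are known (see \cite{Lyu93, Bon12}). We include a proof, which is Deligne's argument from \cite[\S 9]{FL81} written in \'etale cohomology.

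\begin{prop} \label{prop: Barth}
Let $X\subseteq\PP^{N}$ be an lci subscheme of dimension $n$ and codimension $c$. Then every class of degree $i\leq\frac{n-c}{2}$ on $X$ is numerical.
\end{prop}

\begin{proof}
We use cohomology with coefficients in $\QQ_\ell$, where $\ell$ is invertible in $\Bbbk$. It suffices to show that $h^{i}$ spans $H^{2i}(X)$. Let $X^{*}$ be the affine cone over $X$ with the vertex removed. Then $G=(X^{*}\times X^{*})/\mathbb{G}_m$ is an lci scheme of dimension $2n+1$, with projections $p_1,p_2: G\rightarrow X$ and an immersion $j: G\rightarrow\PP^{2N+1}$. The complex $\QQ_\ell[2n+1]$ on $G$ is perverse by \cite[Lem. III.6.5]{KW01}. Hence $K=Rj_{*}\QQ_\ell[2n+1]$ lies in ${}^{p}D^{\geq 0}$, because $Rj_{*}$ is left t-exact \cite[2.2.5]{BBD82}. By Artin's theorem \cite[4.1.2]{BBD82}, the compactly supported cohomology of $K$ on any affine open set vanishes in negative degrees.

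Let $\Delta\subseteq\PP^{2N+1}$ be the diagonal linear subspace. Its complement is covered by $N+1$ affine open sets, so $H^{q}_{c}(\PP^{2N+1}\backslash\Delta,K)=0$ for $q<-N$. The scheme $G$ is closed in a neighbourhood of $\Delta$, and $G\cap\Delta\cong X$. Therefore the restriction $H^{q}(G)\rightarrow H^{q}(G\cap\Delta)$ is injective for $q\leq 2n-N=n-c$.

For such $q$ and $\gamma\in H^{q}(X)$, we get $p_1^{*}\gamma=p_2^{*}\gamma$. If $q=0$, this says that $\gamma$ is constant. If $q>0$, restriction to a fiber of $p_2$ shows that $\gamma$ pulls back to zero on $X^{*}$. Then $\gamma\in h\cdot H^{q-2}(X)$ by the Gysin sequence, and we conclude by induction on $q$.
\end{proof}

\section{\normalsize Lines through a point} \label{section: lines}

The following notation is kept for the rest of the paper. Let $X\subseteq\PP^{N}$ be an lci subscheme of dimension $n$ and codimension $c$, with normal bundle $\cN=(\cI_X/\cI_X^{2})^{\vee}$. Since the theorems are clear for $c\leq 1$, we suppose that $c\geq 2$. Let $f_1,\ldots,f_c\in I_X$ be forms of degrees $d_1,\ldots,d_c$ generating $\cI_X$ at a closed point $x\in X$, which may be singular. We always assume that
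$$n>D:=d_1+\cdots+d_c.$$

Choose coordinates $z_0,\ldots,z_N$ with $x=(1:0:\cdots:0)$. Put $z=(z_1,\ldots,z_N)$ and $P=V(z_0)\cong\PP^{N-1}$. Write $f_i(1,z)=\sum_{j=1}^{d_i}f_{ij}(z)$, where $f_{ij}$ is homogeneous of degree $j$. Let $L\subseteq P$ be the subscheme defined by the ideal $\mathfrak{a}=(f_{ij})\subseteq\Bbbk[z]$. It is nonempty and connected, as $D<N-1$. For a closed point $v\in P$, let $l_v$ be the line joining $x$ and $v$.

\subsection{\normalsize Properties of the normal bundle along the lines}

\begin{lem} \label{lem: cone}
For every form $g\in I_X$, all homogeneous components of $g(1,z)$ lie in $\mathfrak{a}$. Consequently, the cone over $L$ with vertex $x$ is a closed subscheme of $X$, and $v\in L$ if and only if $l_v\subseteq X$.
\end{lem}

\begin{proof}
There is a polynomial $u$ with $u(0)\neq 0$ and $u\cdot g(1,z)\in(f_1(1,z),\ldots,f_c(1,z))\subseteq\mathfrak{a}$. The associated primes of $\mathfrak{a}$ are homogeneous, so they do not contain $u$. Thus $g(1,z)$ lies in the homogeneous ideal $\mathfrak{a}$, and the assertions follow.
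\end{proof}

Let $\rho: B\rightarrow\PP^{N}$ be the blow-up of $x$, and $\pi: B\rightarrow P$ the $\PP^{1}$-bundle given by projection from $x$. It has two disjoint sections $B_0=\rho^{-1}(x)$ and $B_\infty=\rho^{-1}(P)$. Let $H$ and $h$ be the pull-backs of the hyperplane classes of $\PP^{N}$ and $P$. Then $B_0$ is defined by a section $\varepsilon$ of $\OO(H-h)$, and $B_\infty$ by the section $z_0$ of $\OO(H)$. Put $t=\varepsilon/z_0$. We identify $\pi^{-1}(v)$ with $l_v$. Once a vector representing $v$ is chosen, $t$ becomes the coordinate of the point $(1:tv)\in l_v$.

Let $U=\pi^{-1}(L)$. By Lemma \ref{lem: cone}, $\rho|_U$ factors through $X$. The forms $f_i$ give a homomorphism $\varphi:\cN\rightarrow\cG:=\bigoplus_i\OO_X(d_i)$ which is an isomorphism near $x$. Its pull-back to $U$ is therefore injective on every fiber of $\pi$. So there is an exact sequence
\begin{equation} \label{eqn: basic sequence}
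0\rightarrow\cN_U\stackrel{\varphi}{\longrightarrow}\cG_U\rightarrow\cT\rightarrow 0
\end{equation}
in which $\cT$ is flat over $L$, with support finite over $L$ and disjoint from $B_0$. The sequence stays exact after any base change on $L$. The sheaf $T=\pi_{*}\cT$ is locally free. If $a$ denotes its rank, then
\begin{equation} \label{eqn: degree}
\deg(\cN|_{l_v})=D-a\quad\text{for all } v\in L.
\end{equation}

Let $W=\Bbbk^{c}$. For $j\in\mathbb{Z}$, let $W_j\subseteq W$ be the coordinate subspace indexed by those $i$ with $d_i\geq j$. For every integer $k$ we have
$$M_k:=\pi_{*}\cG_U(-kB_0)=\bigoplus_{j\geq k}W_j\otimes\OO_L(j).$$
Since $\cT(-kB_0)=\cT$, the sequence (\ref{eqn: basic sequence}) gives maps $\psi: M_k\rightarrow T$, compatible with the inclusions $M_{k+1}\subseteq M_k$. At a closed point $v\in L$,
$$\Sigma_k(v):=H^{0}(l_v,\cN|_{l_v}(-kx))=\ker(M_k(v)\rightarrow T(v)).$$
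Explicitly, we record $s\in\Sigma_k(v)$ by the Laurent polynomial $\varphi(s)=\sum_{j\geq k}s_jt^{j}$, and call the vectors $s_j\in W_j$ the \textit{coefficients} of $s$.

\begin{lem} \label{lem: Chern classes of T}
Put $m=[\frac{n-c}{2}]$.

$(i)$ We have $c_1(\cN|_L)\equiv(D-a)h$. If all Chern classes of $T$ are numerical, then so are those of $\cN|_L$.

$(ii)$ The classes $c_i(T)$ are numerical for $i\leq m-1$.
\end{lem}

\begin{proof}
Multiplication by $z_0/\varepsilon$, which is regular along the support of $\cT$, gives a map $\theta: T\rightarrow T(1)$. The characteristic matrix $z_0-\varepsilon\theta$ yields a resolution
$$0\rightarrow(\pi^{*}T)(-H)\rightarrow\pi^{*}T\rightarrow\cT\rightarrow 0.$$
Comparing it with (\ref{eqn: basic sequence}), we obtain
\begin{equation} \label{eqn: ch}
\ch(\cG_U)-\ch(\cN_U)=(1-e^{-H})\,\pi^{*}\ch(T).
\end{equation}
Restriction to $U\cap B_\infty\cong L$, on which $H=h$, proves $(i)$.

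Let $Z\subseteq L$ be a subvariety of dimension $i\leq m-1$. Then $\rho$ maps $\pi^{-1}(Z)$ birationally onto the cone over $Z$, a subvariety of $X$ of dimension $i+1$ and degree $\deg(Z)$. By Proposition \ref{prop: Barth}, the degree of the left side of (\ref{eqn: ch}) on $\pi^{-1}(Z)$ is a fixed multiple of $\deg(Z)$. Since $H$ is represented by $B_\infty$, the degree of the right side is that of $\frac{1-e^{-h}}{h}\ch(T)$ on $Z$. So the components of degree at most $m-1$ of $\frac{1-e^{-h}}{h}\ch(T)$ are numerical, and the same follows for $\ch(T)$.
\end{proof}

\subsection{\normalsize Properties of $L$ at a smooth point}

\begin{prop} \label{prop: smooth point}
Assume that $X$ is smooth at $x$. Then every irreducible component of $L$ has dimension at least $a+c$, and all Chern classes of $\cN|_L$ are numerical.
\end{prop}

\begin{proof}
The map $T_{\PP^{N}}(-1)|_X\rightarrow\cN(-1)$ is surjective at $x$. Hence, for $v\in L$, the bundle $\cN(-1)|_{l_v}$ is generically generated by global sections, and $H^{1}(\cN|_{l_v}(-2x))=0$. So $\psi: M_2\rightarrow T$ is surjective, and we get an exact sequence of vector bundles
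\begin{equation} \label{eqn: E}
0\rightarrow E\rightarrow M_2\rightarrow T\rightarrow 0,\qquad b:=\text{rank}(E)=D-c-a.
\end{equation}

The linear forms $f_{11},\ldots,f_{c1}$ are independent and define a subspace $P'\cong\PP^{n-1}$ of $P$. Let $\cJ$ be the ideal sheaf of $L$ in $P'$. The forms $f_{ij}$ with $j\geq 2$ give a surjection $M_2^{\vee}\rightarrow\cJ/\cJ^{2}$, which we regard as a section $\tau$ of $M_2\otimes\cJ/\cJ^{2}$. We claim that it factors through $E^{\vee}$.

By Lemma \ref{lem: cone}, for a form $g\in I_X$ all homogeneous components of $g(1,z)$ vanish on $L$, and those of degree at most one vanish on $P'$. Thus pull-back of functions defines a map $\rho^{*}\cI_X\rightarrow(\pi^{*}\cJ)(-2B_0)$ on $\pi^{-1}(P')$. Its restriction to $U$ is a section $\nu$ of $\cN_U(-2B_0)\otimes\pi^{*}(\cJ/\cJ^{2})$. Evaluating on $f_1,\ldots,f_c$, we see that $\varphi(\nu)=\tau$. By (\ref{eqn: basic sequence}), $\tau$ maps to zero in $\pi_{*}(\cT\otimes\pi^{*}(\cJ/\cJ^{2}))=T\otimes\cJ/\cJ^{2}$. This proves the claim.

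It follows that $L$ is locally defined in $P'$ by $b$ equations. So its components have dimension at least $n-1-b=(n-1-D)+a+c\geq a+c$.

For the second assertion we use whichever of $E$ and $T$ has the smaller rank, as in the proofs of the criteria of Faltings and Netsvetaev \cite{Fal81, Net88}. Put $m=[\frac{n-c}{2}]$. Then $2m\geq n-c-1\geq a+b$. By Lemma \ref{lem: Chern classes of T}$(ii)$ and (\ref{eqn: E}), $c_i(T)$ and $c_i(E)$ are numerical for $i\leq m-1$. If $a\leq m-1$, this covers all Chern classes of $T$. Otherwise $b\leq m$, and $c_b(E)$ is numerical by the claim and Lemma \ref{lem: top Chern class}. Then all Chern classes of $E$ are numerical, and so are those of $T$ by (\ref{eqn: E}). In both cases Lemma \ref{lem: Chern classes of T}$(i)$ applies.
\end{proof}

\section{\normalsize Criteria for complete intersections} \label{section: main}

\subsection{\normalsize A simultaneous modification of the normal bundle}

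The next proposition is the first of the two main steps. It rests on the principle that Chern roots of $\cN$ can be detected on subvarieties of dimension at least $c$. This principle goes back to \cite{BV74} in rank two, and is used in \cite[Prop. 2.1]{Fed26}.

\begin{prop} \label{prop: flag}
Assume that every irreducible component of $L$ has dimension at least $a+c$, and that all Chern classes of $\cN|_L$ are numerical. Then there are integers $e_1,\ldots,e_c$ and a basis $\lambda_1,\ldots,\lambda_c$ of $W^{\vee}$ with the following properties.

$(i)$ $\sum_i e_i=D-a$ and $\sum_i\max(e_i-1,0)\leq D-c$.

$(ii)$ Let $v\in L$, and let $s$ be a section of $\cN|_{l_v}$ over $l_v\backslash\{x\}$. If $\lambda_i(s_j)=0$ whenever $j\leq e_i$, then $s=0$.
\end{prop}

\begin{proof}
Write $c_i(\cN|_L)\equiv\gamma_ih^{i}$, and define complex numbers $e_1,\ldots,e_c$ by
$$\sum_{i=0}^{c}\gamma_iy^{i}=\prod_{i=1}^{c}(1+e_iy).$$
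Then $\sum_i e_i=D-a$ by Lemma \ref{lem: Chern classes of T}$(i)$. For an integer $k$, let $n_k$ be the number of indices $i$ with $e_i=k$. Put $d=\max_i d_i$ and $\Lambda_k=W$ for $k>d$. By descending induction on $k\leq d$, we will construct a subspace $\Lambda_k\subseteq\Lambda_{k+1}$ of codimension $n_k$ such that
\begin{equation} \tag{$*_k$}
\text{if } v\in L,\ s\in\Sigma_k(v)\ \text{ and } s_j\in\Lambda_j\ \text{ for all } j\geq k,\ \text{ then } s=0.
\end{equation}
For $k>d$ this holds because $M_k=0$.

\medskip

Step 1. Assume $(*_{k+1})$, and let
$$M'=\bigoplus_{j>k}(\Lambda_j\cap W_j)\otimes\OO_L(j)\subseteq M_{k+1}.$$
Condition $(*_{k+1})$ says that $\psi|_{M'}$ is injective on every fiber. So $T'=T/\psi(M')$ is locally free, of rank at most $a$. Let $W'=\Lambda_{k+1}\cap W_k$. On $L\times\PP(W')$, the line bundle $\cL=\OO_L(k)\boxtimes\OO(-1)$ is a subbundle of the summand $W_k\otimes\OO_L(k)$ of $M_k$. Let $J\subseteq L\times\PP(W')$ be the zero scheme of the induced map $\cL\rightarrow T'$. Each nonempty fiber of $J\rightarrow\PP(W')$ is locally defined in $L$ by at most $a$ equations. Hence it has dimension at least $c$.

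On $J$ there is a unique map $\cL\rightarrow M'$ whose sum with the inclusion $\cL\rightarrow M_k$ is annihilated by $\psi$. By the base change of (\ref{eqn: basic sequence}), this sum is a section of $\cN_U(-kB_0)\otimes\cL^{-1}$ on $U\times_LJ$. Over a closed point $(v,[w])\in J$ it gives, up to a scalar, the element $s\in\Sigma_k(v)$ with $s_k=w$ and $s_j\in\Lambda_j$ for all $j>k$.

We claim that $s$ does not vanish at the point $v\in l_v$, where $t=\infty$. Otherwise $ts$ would be a nonzero element of $\Sigma_{k+1}(v)$. Its coefficients satisfy
$$(ts)_{k+1}=w\in\Lambda_{k+1},\qquad (ts)_j=s_{j-1}\in\Lambda_{j-1}\subseteq\Lambda_j\quad(j>k+1),$$
which contradicts $(*_{k+1})$. Restricting to $B_\infty$, we conclude that $\cN|_L\otimes\cL^{-1}$ has a nowhere vanishing section on $J$.

\medskip

Step 2. We show that the image of $J$ in $\PP(W')$ contains no subvariety of dimension $n_k$. Suppose that $Z$ is such a subvariety. By Step 1 there is a subvariety $J'\subseteq J$ which maps onto $Z$ and has dimension $q\geq n_k+c$. Let $\zeta$ be the hyperplane class of $\PP(W')$, so that $\zeta^{n_k+1}\cap[J']=0$. By Subsection \ref{subsection: numerical},
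\begin{align*}
0&=\deg\big(c_c(\cN|_L\otimes\cL^{-1})\,h^{q-c}\cap[J']\big)
=\deg\Big(\prod_{i=1}^{c}\big(\zeta+(e_i-k)h\big)\,h^{q-c}\cap[J']\Big)\\
&=\prod_{e_i\neq k}(e_i-k)\cdot\deg\big(\zeta^{n_k}h^{q-n_k}\cap[J']\big).
\end{align*}
The last degree is positive, being $\deg(Z)$ times the degree of a general fiber of $J'\rightarrow Z$. This is a contradiction.

The image of $J$ is closed, and $\dim(\Lambda_{k+1})\geq n_k$ since the numbers $n_j$ add up to at most $c$. So for a general subspace $\Lambda_k\subseteq\Lambda_{k+1}$ of codimension $n_k$, the image is disjoint from $\PP(\Lambda_k)$. Suppose $s\in\Sigma_k(v)$ were a nonzero element with $s_j\in\Lambda_j$ for all $j\geq k$. Then $s_k\neq 0$ by $(*_{k+1})$, and $(v,[s_k])$ would be a point of $J$ lying over $\PP(\Lambda_k)$. Hence $(*_k)$ holds, and the induction is complete.

\medskip

Step 3. Let $\delta_j=\dim(W/\Lambda_j)=\sum_{j\leq k\leq d}n_k$. By $(*_k)$, the space $\Sigma_k(v)$ injects into $\bigoplus_{j\geq k}W_j/(W_j\cap\Lambda_j)$. By (\ref{eqn: degree}) and the Riemann--Roch theorem on $l_v$, for every $k$ we get
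\begin{equation} \label{eqn: count}
D-a+c(1-k)\leq\sum_{j\geq k}\dim\big(W_j/(W_j\cap\Lambda_j)\big)\leq\sum_{j\geq k}\delta_j.
\end{equation}
Letting $k\rightarrow-\infty$, we find that $\delta_j=c$ for $j\ll 0$. In other words, all $e_i$ are integers not exceeding $d$, and $\delta_j$ is the number of indices $i$ with $e_i\geq j$. For $k\ll 0$ the right side of (\ref{eqn: count}) is then $\sum_i(e_i-k+1)$, which equals the left side. Hence $\delta_j\leq\dim(W_j)$ for all $j$, and
$$\sum_i\max(e_i-1,0)=\sum_{j\geq 2}\delta_j\leq\sum_{j\geq 2}\dim(W_j)=D-c.$$
This proves $(i)$. Finally, choose a basis of $W^{\vee}$ with $\Lambda_j=\bigcap_{e_i\geq j}\ker(\lambda_i)$ for all $j$. A section over $l_v\backslash\{x\}$ lies in $\Sigma_k(v)$ for some $k$, so $(ii)$ follows from $(*_k)$.
\end{proof}

The proof of the second step is postponed to Section \ref{section: criterion}.

\begin{prop} \label{prop: criterion}
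If there are integers $e_i$ and a basis $\lambda_i$ of $W^{\vee}$ satisfying $(i)$ and $(ii)$ of Proposition \ref{prop: flag}, then $X$ is a complete intersection.
\end{prop}

\subsection{\normalsize When $X$ has a smooth point}

\begin{proof}[Proof of Theorem \ref{thm: smooth point}]
Let $x$ be the given smooth point. By Proposition \ref{prop: smooth point}, the hypotheses of Proposition \ref{prop: flag} are satisfied. So $X$ is a complete intersection by Proposition \ref{prop: criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: quadratic}]
Being reduced, $X$ has a smooth point $x$. As $\cI_X(2)$ is globally generated, some $c$ quadrics in $I_X$ generate $\cI_X$ at $x$. Now Theorem \ref{thm: smooth point} applies.
\end{proof}

The following consequence makes no assumption on the singularities.

\begin{cor} \label{cor: non-lci locus}
Let $Y\subseteq\PP^{n+c}$ be a variety of dimension $n$ which is a generically reduced component of an intersection of hypersurfaces of degrees $d_1,\ldots,d_c$. Assume that $n>D=d_1+\cdots+d_c$ and that $Y$ is not a complete intersection. Then the locus where $Y$ is not lci has dimension at least $n-D-1$.
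\end{cor}

\begin{proof}
Suppose not, and cut $Y$ successively by $n-D-1$ general hyperplanes. By Bertini's theorem all these sections are integral. The last one is lci of dimension $D+1$, and the given hypersurfaces define it near a smooth point. So it is a complete intersection by Theorem \ref{thm: smooth point}.

It remains to recall why a variety $Z$ is a complete intersection if a hyperplane section $Z'$ is a complete intersection of positive dimension. The maps $H^{1}(\cI_Z(k-1))\rightarrow H^{1}(\cI_Z(k))$ are then surjective for all $k$. These groups vanish for $k<0$, hence for all $k$. So the ideal of $Z'$ in the hyperplane is the reduction of $I_Z$ modulo a linear form, and the two ideals have the same number of generators. It follows that $Y$ is a complete intersection, a contradiction.
\end{proof}

\begin{rmk}
Near a smooth point, a variety of degree $e$ and codimension $c$ is defined by $c$ cones of degree $e$, obtained from general projections. So Corollary \ref{cor: non-lci locus} holds with $D=ce$. For varieties, this shows that one can take $N(c,e)=ce+2$ in \cite[Thm. 1.1]{ESS21}, and that the singular locus can be replaced there by the non-lci locus.
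\end{rmk}

\subsection{\normalsize Arbitrary local complete intersections}

\begin{lem} \label{lem: bound on a}
Assume that $X$ is defined in degree $d\geq 2$, that $d_1=\cdots=d_c=d$, and that $n\geq\frac{5}{2}cd$. Then all Chern classes of $\cN$ are numerical, and $a<\frac{3}{2}cd$.
\end{lem}

\begin{proof}
The first assertion follows from Proposition \ref{prop: Barth}, as $n\geq 3c$. Write $c(\cN^{\vee}(d))\equiv\prod_i(1+\alpha_ih)$ with $\alpha_i\in\mathbb{C}$. Then $\sum_i\alpha_i=a$ by (\ref{eqn: degree}). Define $\eta_k$ by $\sum_k\eta_ky^{k}=\prod_i(1-\alpha_iy)^{-1}$.

On the blow-up of $\PP^{N}$ along $X$, let $H$ be the pull-back of the hyperplane class and $\widetilde{X}$ the exceptional divisor. The class $\xi=dH-\widetilde{X}$ is globally generated. Hence the numbers $\mu_j=\xi^{j}H^{N-j}$ satisfy $\mu_0=1$, $\mu_j\geq 0$ and
$$d\mu_j-\mu_{j+1}=\xi^{j}H^{N-1-j}\widetilde{X}\geq 0\qquad(0\leq j\leq N-1).$$
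In particular, $\mu_j\leq d^{j}$. Since $X$ is lci, $\widetilde{X}$ is the bundle of rank one quotients of $\cN^{\vee}(d)$, and $\xi$ restricts to its tautological class. For $j=c-1+k$, the displayed number is therefore $\eta_k\deg(X)$. Thus
$$0\leq\eta_k\leq d^{\,c+k}\qquad(0\leq k\leq n).$$

We now use an elementary estimate of the kind found in Tur\'an's power sum method. Let $\alpha_1$ have the largest absolute value among the $\alpha_i$, and put $\beta=|\alpha_1|/d$. Comparing the coefficients of $y^{n}$ in $(1-\alpha_1y)^{-1}=\prod_{i\geq 2}(1-\alpha_iy)\cdot\sum_k\eta_ky^{k}$, we get
$$(\beta d)^{n}\leq\sum_{j=0}^{c-1}\binom{c-1}{j}(\beta d)^{j}d^{\,c+n-j},\qquad\text{that is,}\qquad\beta^{n}\leq d^{\,c}(1+\beta)^{c-1}.$$
Suppose $\beta\geq\frac{3}{2}$. The function $\beta^{5d/2}/(1+\beta)$ is increasing and $(\frac{3}{2})^{5/2}>\frac{5}{2}$, so $\beta^{5d/2}/(1+\beta)>(\frac{5}{2})^{d-1}\geq d$. This gives $\beta^{n}>d^{\,c}(1+\beta)^{c}$, which is impossible. Hence $\beta<\frac{3}{2}$, and $a\leq c\beta d<\frac{3}{2}cd$.
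\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: general}]
If $d=1$, then $X$ is a linear space. Let $d\geq 2$. Take any closed point $x\in X$, and $c$ forms of degree $d$ in $I_X$ generating $\cI_X$ at $x$. Then $D=cd<n$. By Lemma \ref{lem: bound on a}, the Chern classes of $\cN|_L$ are numerical and $D+a<n$. Since $L\subseteq P$ is defined by $D$ forms, its components have dimension at least $n+c-1-D\geq a+c$. The theorem now follows from Propositions \ref{prop: flag} and \ref{prop: criterion}.
\end{proof}

\section{\normalsize Proof of Proposition \ref{prop: criterion}} \label{section: criterion}

Subsection \ref{subsection: lemmas} contains two general lemmas on complexes, which are applied in Subsection \ref{subsection: gluing} to a complex on $B$. For a finite sequence $u$ of sections of line bundles, $K(u)$ denotes the Koszul complex, placed in nonpositive cohomological degrees. The sequence need not be regular, and some of its members may be zero. Restrictions of complexes to closed subschemes are taken in the derived sense. We put $S=\Bbbk[z_0,\ldots,z_N]$, $S_{+}=(z_0,\ldots,z_N)$ and $H^{q}_{*}(\cF)=\bigoplus_{k\in\mathbb{Z}}H^{q}(\PP^{N},\cF(k))$. We write $R\Gamma_{*}$ for the corresponding derived functor to graded $S$-modules.

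\subsection{\normalsize Two lemmas on complexes} \label{subsection: lemmas}

The first lemma extends to complexes the usual proof that a vector bundle on $\PP^{N}$ is trivial if it is trivial on all lines through a point (see \cite[Thm. I.3.2.1]{OSS80}).

\begin{lem} \label{lem: rigidity}
Let $\cA$ be a perfect complex on $B$, and $v\in P$ a closed point. Assume that all cohomology sheaves of $\cA|_{l_v}$ are trivial vector bundles. Then $\pi^{*}R\pi_{*}\cA\rightarrow\cA$ is an isomorphism over a neighbourhood of $v$.
\end{lem}

\begin{proof}
By base change, the restriction of this map to $l_v$ is $R\Gamma(l_v,\cA|_{l_v})\otimes\OO_{l_v}\rightarrow\cA|_{l_v}$. This is an isomorphism, by induction on the number of nonzero cohomology sheaves. So the cone of the map is a perfect complex whose support is disjoint from $l_v$. The lemma follows since $\pi$ is proper.
\end{proof}

\begin{lem} \label{lem: Koszul criterion}
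Let $u=(u_1,\ldots,u_m)$ and $g=(g_1,\ldots,g_{m+c})$ be sequences of sections of line bundles on $\PP^{N}$, all lying in $S_{+}$, where $m\leq n-2$. If $\OO_X\otimes K(u)\cong K(g)$ in the derived category of $\PP^{N}$, then $X$ is a complete intersection.
\end{lem}

\begin{proof}
Put $\cF_j=\OO_X\otimes K(u_1,\ldots,u_j)$. As $X$ is Cohen--Macaulay of pure dimension $n$, the module $H^{q}_{*}(\OO_X)$ has finite length for $0<q<n$. Hence $H^{q}_{*}(\cF_j)$ has finite length for $0<q<n-j$. We prove by descending induction on $j$ that
\begin{equation} \label{eqn: vanishing}
H^{q}_{*}(\cF_j)=0\qquad\text{for } 0<q<n-j.
\end{equation}
This holds for $j=m$, because $K(g)$ consists of sums of line bundles in degrees $-(m+c),\ldots,0$. Assume it for some $j\geq 1$. Up to a twist, $\cF_j$ is the cone of $u_j$ acting on $\cF_{j-1}$. So $u_j$ acts surjectively on $H^{q}_{*}(\cF_{j-1})$ for $0<q<n-j$. It acts injectively for $q=n-j$, as $n-j\geq 2$. These modules have finite length and $u_j\in S_{+}$, so they vanish. This proves (\ref{eqn: vanishing}).

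Let $R=H^{0}_{*}(\OO_X)$, a finitely generated $S$-module. By (\ref{eqn: vanishing}) for $j=0$, the cone of $R\rightarrow R\Gamma_{*}(\OO_X)$ has cohomology only in degree $n$. Likewise, the cone of $S\rightarrow R\Gamma_{*}(\OO_{\PP^{N}})$ has cohomology only in degree $N$. Since $n-m=N-(m+c)>0$, applying $\tau_{\leq 0}R\Gamma_{*}$ to the given isomorphism yields
$$R\otimes_SK(u;S)\cong K(g;S)$$
in the derived category of graded $S$-modules. Both Koszul complexes have zero differential modulo $S_{+}$. Taking the derived tensor product with $\Bbbk=S/S_{+}$, we obtain
$$(1+y)^{m}\sum_i\dim\text{Tor}^{S}_{i}(R,\Bbbk)\,y^{i}=(1+y)^{m+c}.$$
So $R$ has one generator and $c$ relations. Its annihilator is $I_X$, which is therefore generated by $c$ forms.
\end{proof}

\subsection{\normalsize A complex on the blow-up} \label{subsection: gluing}

\begin{proof}[Proof of Proposition \ref{prop: criterion}]
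Put
$$F_i=\lambda_i\big(f_1(1,z),\ldots,f_c(1,z)\big)=\sum_j g_{ij},$$
where $g_{ij}\in H^{0}(P,\OO(j))$ and $g_{ij}=0$ for $j\leq 0$. All $g_{ij}$ vanish on $L$. Consider the sequences
$$w=(g_{ij})_{1\leq i\leq c,\ 1\leq j<e_i},\qquad p=(g_{1e_1},\ldots,g_{ce_c}).$$
By property $(i)$, the length $r$ of $w$ is at most $D-c$. Hence
\begin{equation} \label{eqn: room}
n-1-r\geq c\geq 2.
\end{equation}
By Lemma \ref{lem: Koszul criterion}, it suffices to prove that, on $\PP^{N}$,
\begin{equation} \label{eqn: goal}
\OO_X\otimes K(z_0,w)\cong K(z_0,w,p).
\end{equation}

\medskip

Step 1. We construct a perfect complex $\cA$ on $B$. Regard $g_{ij}$ as a section of $\OO_B(jh)$. On $B\backslash B_\infty$, the quotient $t=\varepsilon/z_0$ is a section of $\OO(-h)$ defining $B_0$, and $\rho^{*}F_i=\sum_jt^{j}g_{ij}$. Put
$$\widetilde{F}_i=\sum_{j\geq e_i}t^{j-e_i}g_{ij}\in H^{0}(B\backslash B_\infty,\OO(e_ih)).$$
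Away from $B_0\cup B_\infty$ we have
\begin{equation} \label{eqn: triangular}
\rho^{*}F_i=t^{e_i}\widetilde{F}_i+\sum_{1\leq j<e_i}t^{j}g_{ij}.
\end{equation}
Choose a neighbourhood of $x$ in $\PP^{N}\backslash P$ on which $F_1,\ldots,F_c$ generate $\cI_X$, and let $\Omega\subseteq B$ be its preimage. Then $B$ is covered by $\Omega$ and $B\backslash B_0=\PP^{N}\backslash\{x\}$. Define
$$\cA_1=K(w,\widetilde{F}_1,\ldots,\widetilde{F}_c)\ \text{ on }\Omega,\qquad\cA_2=K(w)\otimes\OO_X\ \text{ on } B\backslash B_0.$$
On the intersection, $t$ is invertible. So the change of generators (\ref{eqn: triangular}) identifies $\cA_1$ with $K(w)\otimes K(F_1,\ldots,F_c)$, which maps quasi-isomorphically to $\cA_2$. Two complexes which are isomorphic on the intersection of two open sets glue: one takes the shifted cone of the Mayer--Vietoris map between their derived direct images. Let $\cA$ be the resulting complex on $B$. It is perfect, being locally isomorphic to a Koszul complex.

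Identify $B_0$ and $B_\infty$ with $P$. Then $\cA|_{B_0}=K(w,p)$, since $\widetilde{F}_i|_{B_0}=g_{ie_i}$. Hence the direct images of $\cA|_{B_\infty}$ and $\cA|_{B_0}$ under $P\subseteq\PP^{N}$ are the two sides of (\ref{eqn: goal}). We have to show that these two restrictions are isomorphic.

\medskip

Step 2. Let $v\in L$ and $l=l_v$. We show that the cohomology sheaves of $\cA|_l$ are trivial bundles. All $g_{ij}$, and hence all $\widetilde{F}_i$, vanish on $l$, and $\OO(h)|_l$ is trivial. Thus $\cA_1|_l$ has zero differential, and its cohomology sheaf in degree $-q$ is $\bigwedge^{q}(\OO^{r}\oplus\OO^{c})$. Since $l\subseteq X$ and $X$ is lci, we have $\mathcal{T}or_q(\OO_X,\OO_l)=\bigwedge^{q}\cN^{\vee}|_l$, as computed by the Koszul complex of any $c$ local generators of $\cI_X$. So the cohomology sheaf of $\cA_2|_l$ in degree $-q$ is $\bigwedge^{q}(\OO^{r}\oplus\cN^{\vee}|_l)$. By construction, the gluing map in degree $-q$ is the $q$-th exterior power of the one in degree $-1$, and the latter is given by (\ref{eqn: triangular}).

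It follows that $\mathcal{H}^{-q}(\cA|_l)=\bigwedge^{q}\cV$ for a vector bundle $\cV$ on $l$, which fits into an exact sequence
$$0\rightarrow\OO_l^{\,r}\rightarrow\cV\rightarrow(\cN')^{\vee}\rightarrow 0.$$
Here $(\cN')^{\vee}$ agrees with $\cN^{\vee}|_l$ away from $x$, and has the basis $t^{-e_1}F_1,\ldots,t^{-e_c}F_c$ at $x$. Dually, $\cN'$ consists of the rational sections $s$ of $\cN|_l$ which are regular away from $x$ and for which $\lambda_i(\varphi(s))$ has order at least $e_i$ at $t=0$, for all $i$.

By (\ref{eqn: degree}) and property $(i)$, $\deg(\cN')=D-a-\sum_ie_i=0$. Property $(ii)$ says exactly that $H^{0}(l,\cN'(-x))=0$. So $\cN'$ is trivial. As $H^{1}(l,\OO_l)=0$, the bundle $\cV$ is trivial too, and so are its exterior powers.

\medskip

Step 3. By Lemma \ref{lem: rigidity}, there is an open set $P^{o}\subseteq P$ containing $L$ over which $\cA\cong\pi^{*}R\pi_{*}\cA$. In particular, $\cA|_{B_0}$ and $\cA|_{B_\infty}$ are isomorphic on $P^{o}$. Their supports are the closed subsets
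$$Z_0=V(w,p)\qquad\text{and}\qquad Z_\infty=X\cap V(w)$$
of $P$, and both contain $L$. Let $v\in P^{o}$ be a closed point of $Z_0$ or of $Z_\infty$. Then $v$ lies in the support of $R\pi_{*}\cA$, so the whole fiber $l_v$ lies in the support of $\cA$. By the definition of $\cA_2$, this gives $l_v\subseteq X$, that is, $v\in L$. Hence the set $L$ is open and closed both in $Z_0$ and in $Z_\infty$.

The set $Z_0$ is connected, as it is defined by at most $r+c\leq D<N-1$ forms. So $Z_0=L$. By (\ref{eqn: room}), every irreducible component of $Z_\infty$ has dimension at least $c$. Such a component meets $V(p)$, hence it meets $Z_0=L$, and so it is contained in $L$. Thus $Z_\infty=L$ as well.

Both $\cA|_{B_0}$ and $\cA|_{B_\infty}$ are therefore supported in $P^{o}$, so each of them is the derived direct image of its restriction to $P^{o}$. Hence they are isomorphic on $P$. This proves (\ref{eqn: goal}), and with it the proposition.
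\end{proof}

\end{document}
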